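\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{openproblem}[thm]{Open Problem}
\numberwithin{equation}{section}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ep}{\varepsilon}
\newcommand{\IL}{\Delta_\infty}

\begin{document}
\title[Nonuniqueness for the infinity Laplacian in the plane]{Nonuniqueness for the infinity Laplace equation with a nonnegative right-hand side in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a smooth function $f$ on the closed unit disk, positive everywhere except at the center, for which the normalized infinity Laplace equation $-\IL u=f$ has a continuum of viscosity solutions vanishing on the boundary. Thus the uniqueness theorem for $f>0$ does not extend to $f\geq0$, even in two dimensions. This answers a question of Peres, Schramm, Sheffield, and Wilson and disproves a conjecture of Armstrong and Smart.

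In the plane the equation is a conservation law away from critical points, which obstructs simple examples. We get around this with a hierarchy of thin layers. Each layer halves the slopes of a subsolution and a supersolution while almost preserving their ratio. The layers are built inductively from an explicit periodic infinity harmonic function and glued by a finite difference argument.
\end{abstract}

\maketitle

\section{Introduction}

This article concerns the Dirichlet problem
\begin{equation}\label{DP}
\left\{\begin{aligned}
-\IL u:=-|Du|^{-2}\langle D^2u\,Du,Du\rangle&=f&&\text{in }\Omega,\\
u&=g&&\text{on }\partial\Omega,
\end{aligned}\right.
\end{equation}
which describes the continuum limit of tug-of-war with running payoff $f$.

Jensen \cite{J} proved uniqueness for $f\equiv0$. Peres, Schramm, Sheffield, and Wilson \cite{PSSW} proved it for $\inf f>0$, and gave a planar counterexample in which $f$ changes sign. Lu and Wang \cite{LW} gave a PDE proof for $f>0$. Armstrong and Smart \cite{AS} showed that \eqref{DP} always has a maximal and a minimal solution, and that these agree for generic $f$.

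Whether $f\geq0$ suffices was asked in \cite{PSSW} and again in \cite[Open Problem 7.1]{AS}. The answer was expected to be positive. Indeed, the finite difference equation of \cite{AS} has exactly one solution when $f\geq0$, and \cite[Conjecture 7.2]{AS} predicts a comparison principle which would imply the same for \eqref{DP}. We show that the answer is negative in the plane. The function $f$ can be smooth and have a single zero.

The plane is the most rigid setting for this question. A planar example yields examples in all higher dimensions by rotation. Moreover, if $u$ is a smooth function of two variables and $\theta$ is a local branch of the argument of $Du$, then
\begin{equation}\label{conservation}
\IL u=\operatorname{div}\bigl(Du-\theta\,(Du)^\perp\bigr).
\end{equation}
We do not use this identity in the proofs, but it explains their shape.

Our goal is a subsolution $u$ and a supersolution $v$ which both decrease away from the origin. Their slopes should tend to zero at the origin, with $u$ always steeper than $v$ by a definite factor. For this we want thin layers across which both slopes are halved. Formula \eqref{conservation} indicates that a layer without critical points can only subtract the same amount from both slopes. It preserves their difference, whereas we need to preserve their ratio.

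We call a layer which nearly preserves the ratio a \emph{relay}. To build one, we start from a periodic function $h$ which has slope $1$ on one side and $1/2$ on the other, and which is infinity harmonic except at a row of conical peaks. Every multiple of $h$ has the same structure, so only the peaks stand in the way. We cut each peak off along a level curve, using a second kind of layer called an \emph{absorber}. Behind an absorber, both functions descend with nearly the same small slope $\beta$. This descent is led out through a gap near a saddle of $h$, at a cost which is a power of $\beta$. In turn, a stack of relays gives an absorber with a much smaller $\beta$.

Alternating these two steps produces relays of any accuracy, with quasipolynomial bounds on $f$. Placing them on concentric circles gives the example.

Several ingredients come from earlier work. The hodograph link between planar infinity harmonic functions and the heat equation is due to Aronsson \cite{A68}, as is the saddle $|x_1|^{4/3}-|x_2|^{4/3}$ \cite{A84}. Brustad \cite{B1,B2} has used this link to construct and study solutions, including one given by a theta function. Our gluing lemma rests on the passage to finite differences in \cite{AS}. The first absorber imitates Jensen's gradient constraint \cite{J}.

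\section{Preliminaries and main results}

\subsection*{Notation}
We write $x=(x_1,x_2)$, and $e_1,e_2$ for the coordinate vectors. The letters $C$ and $c$ denote positive absolute constants which may change from line to line. Numbered constants are fixed. A function is \emph{$F$-Lipschitz} if it is locally Lipschitz with constant $F$. We set
\[
L_{a,b}(s):=\begin{cases}as&\text{if }s\leq0,\\ bs&\text{if }s\geq0,\end{cases}
\qquad L:=L_{1,1/2}.
\]
Throughout, $\eta>0$ is a sufficiently small number. The constants $C$ and $c$ do not depend on $\eta$ until it is fixed in Section \ref{sec:iteration}.

\subsection*{The infinity Laplace equation}
Differential inequalities are meant in the viscosity sense. At a critical point of a test function $\varphi$, the quantity $\IL\varphi$ is read as the largest eigenvalue of $D^2\varphi$ when testing a subsolution, and as the smallest when testing a supersolution. A \emph{subsolution for $f$} satisfies $-\IL u\leq f$, and supersolutions are defined in the same way.

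We use the following known results. References to \cite{AS} follow the numbering of the June 2009 arXiv version.

\begin{itemize}
\item[(A)] For bounded continuous $f$ and continuous $g$, problem \eqref{DP} has solutions $\underline u\leq\bar u$. Every subsolution below $g$ on $\partial\Omega$ lies below $\bar u$, and every supersolution above $g$ lies above $\underline u$. The comparison principle holds if $f>0$ in $\Omega$ \cite[Theorems 2.14 and 2.18]{AS}.

\item[(B)] A subsolution for a constant $k\geq 0$ obeys comparison with the functions $a+b|x-z|-\frac k2|x-z|^2$ on domains not containing $z$. Its local Lipschitz constant at $x$ is at most $r^{-1}\operatorname{osc}_{B(x,r)}u+kr/2$ \cite[Lemmas 5.1 and 5.2]{AS}.

\item[(C)] Write $w^\ep(x)$ and $w_\ep(x)$ for the maximum and minimum of $w$ on $\bar B(x,\ep)$, and let $\IL^\ep w:=\ep^{-2}(w^\ep+w_\ep-2w)$. If $-\IL w\leq f$ near $\bar B(x,2\ep)$, then $-\IL^\ep w^\ep(x)\leq f^{2\ep}(x)$ \cite[Proposition 5.3]{AS}.

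\item[(D)] Planar infinity harmonic functions are locally $C^{1,\alpha}$, for an absolute constant $\alpha>0$ \cite{ES}.

\item[(E)] Let $w$ be continuous in a disk and infinity harmonic away from its center $z$. Then either $w$ is infinity harmonic in the disk, or $w(x)=w(z)+a|x-z|+o(|x-z|)$ with $a\neq0$ \cite{SWY}.

\item[(F)] A nonzero solution of the heat equation on the circle has finitely many zeros at each positive time. Their number does not increase, and it drops whenever there is a multiple zero \cite{Ang}.
\end{itemize}
Statements (B) and (C) have symmetric versions for supersolutions.

\subsection*{Main results}

\begin{thm}\label{thm:main}
Let $\Omega$ be the unit disk in $\R^2$. There exists $f\in C^\infty(\bar\Omega)$, with $f(0)=0$ and $f>0$ in $\bar\Omega\setminus\{0\}$, such that the maximal and minimal solutions of
\begin{equation}\label{disk}
-\IL u=f\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega
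\end{equation}
satisfy $\underline u(0)<\bar u(0)$. Every number in $[\underline u(0),\bar u(0)]$ is the value at the origin of a solution of \eqref{disk}.
\end{thm}

Since $f\geq0$, the function $\underline u$ has no strict local minimum. Also, the finite difference problem of \cite{AS} has only one solution for this $f$ \cite[Corollary 2.8]{AS}, and that solution cannot converge to both $\underline u$ and $\bar u$. This gives the following.

\begin{cor}
Conjecture 7.2 of \cite{AS} is false in the plane, and Open Problems 7.1 and 7.3 of \cite{AS} have negative answers there.
\end{cor}

\begin{remark}
If $u$ solves \eqref{disk}, then $u(x_1,|x'|-2)$, with $x'\in\R^{n-1}$, solves the corresponding problem in a solid of revolution in $\R^n$. This is seen by restricting test functions to a meridian plane.
\end{remark}

The proof of Theorem \ref{thm:main} is organized around the following objects.

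\begin{definition}\label{def:wall}
Let $F\geq2$. A pair $(u,v)$ is \emph{$F$-admissible} in an open set if $u$ and $v$ are $F$-Lipschitz and
\[
-\IL u\leq f,\qquad -\IL v\geq f+1/F
\]
for some $F$-Lipschitz function $f$ with $0\leq f\leq F$.

Let $L_u,L_v$ be functions of the form $L_{a,b}$ with $|a|,|b|\leq2$. A \emph{wall} with profiles $(L_u,L_v)$, error $\ep$, and complexity $F$ is an $F$-admissible pair in the strip $\{|x_1|<2\}$ such that
\[
|u(x)-L_u(x_1)|\leq\ep,\qquad |v(x)-L_v(x_1)|\leq\ep .
\]
A \emph{relay with ratio $\lambda$} is a wall with profiles $(\lambda L,L)$ for which $u,v,f$ are periodic in $x_2$, with period at most $1$. A \emph{$(\lambda,\beta)$-absorber} is a wall with profiles $(L_{\lambda,-(1-\eta)\beta},L_{1,-\beta})$ and error $\beta^4$.
\end{definition}

\begin{thm}\label{thm:relay}
There exist $\eta>0$ and $C$ such that, for every $0<\ep<1/3$, there is a relay with ratio $1+\eta/2$, error $\ep$, and complexity at most $\exp(C|\log\ep|^C)$.
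\end{thm}

The essential point is that the ratio does not tend to $1$ with $\ep$.

\subsection*{Overview of this article}
Section \ref{sec:glue} collects the gluing tools, and Section \ref{sec:first} constructs the first absorber. The periodic function $h$ is built in Section \ref{sec:h}. In Section \ref{sec:cell} we turn an absorber into a relay. Section \ref{sec:iteration} contains the iteration and the proofs of Theorems \ref{thm:relay} and \ref{thm:main}. Two questions are listed in Section \ref{sec:open}.

\section{Gluing subsolutions and supersolutions}\label{sec:glue}

We often define a subsolution by \emph{patching}. Let $w_i$ be continuous on the closures of the sets $U_i$ of a locally finite open cover. Suppose that at every point of $\partial U_i$ we have $w_i<w_j$ for some $j$ such that $U_j$ contains that point. Then
\[
w(x):=\max\{w_i(x):x\in U_i\}
\]
is locally a maximum of finitely many of the $w_i$. It is therefore a subsolution for $f$ if each $w_i$ is one at the points where $w=w_i$. Supersolutions are patched in the same way with minima.

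A supersolution $v$ for $f\geq0$ is \emph{$F$-nondegenerate} if every test function $\varphi$ touching it from below satisfies
\[
\max\{-\IL\varphi-f,\ |D\varphi|\}\geq1/F
\]
at the point of contact. This property survives patching.

\begin{lem}\label{lem:strict}
Let $v$ be an $F$-nondegenerate supersolution for $f\geq0$. If $\Psi$ is smooth, with $\Psi'\geq1$ and $\Psi''\leq-\kappa<0$, then
\[
-\IL\Psi(v)\geq f+\min\{1/F,\kappa/F^2\}.
\]
In particular, if $|v|\leq F$ and $0<\sigma<1/2$, there is such a $\Psi$ with $\Psi'\leq2$, $|\Psi(v)-v|\leq\sigma$, and $-\IL\Psi(v)\geq f+(\sigma/F)^C$.
\end{lem}

\begin{proof}
Apply the identity $\IL\Psi(\varphi)=\Psi'(\varphi)\IL\varphi+\Psi''(\varphi)|D\varphi|^2$ to test functions. For the last claim, take $\Psi(s)=s+\kappa(2Fs-s^2/2)$ with $\kappa=\sigma/(3F^2)$.
\end{proof}

\begin{remark}\label{rem:zoom}
Suppose $u$ is a subsolution and $v$ a nondegenerate supersolution for $f$ in $\{|x_1|<2R\}$, and that they lie within $B$ of given profiles. Replace $u,v,f$ by $u(Rx)/R$, $v(Rx)/R$, $Rf(Rx)$, and apply Lemma \ref{lem:strict}. The result is a wall with error $2B/R$, whose complexity is polynomial in $R$, $1/B$, and the original bounds. We call this \emph{zooming out}.
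\end{remark}

The next lemma turns a function which is locally close to supersolutions into a true supersolution. Its Dirichlet problem is strictly monotone in $w$. Comparison and existence therefore follow from the standard theory \cite[Sections 3, 4, and 9]{CIL}, with the functions in (B) as boundary barriers.

\begin{lem}\label{lem:correct}
Let $U$ be bounded and open, $F\geq2$, and $K\geq F^2$. Let $w_0$ and $f$ be $F$-Lipschitz on $\R^2$, with $|f|\leq F$, and let $w$ solve
\[
-\IL w=f+K(w_0-w)\ \text{ in }U,\qquad w=w_0\ \text{ outside }U.
\]
Then $|w-w_0|\leq CFK^{-1/2}$ and $w$ is $CK$-Lipschitz. Moreover:
\begin{enumerate}
\item If $w_0$ is a supersolution for $f$ in $U$, then $w\leq w_0$.
\item Suppose that on each set $U\cap B(x,1/F)$ the function $w_0$ is within $\sigma$ of some supersolution for $f$. Then, for $0<\ep<1/(3F)$,
\[
-\IL w\geq f-C(K^2\ep+\sigma\ep^{-2})\quad\text{in }U.
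\]
\end{enumerate}
The symmetric statements hold for subsolutions.
\end{lem}

\begin{proof}
Let $(x,y)$ maximize $w(x)-w_0(y)-F\sqrt K|x-y|^2$ over $\bar U\times\R^2$. Then
\[
\max(w-w_0)\leq(w-w_0)(x)+F/(4\sqrt K).
\]
If $x\in U$, the equation gives $K(w-w_0)(x)\leq F+2F\sqrt K$. Together with the symmetric argument, this bounds $|w-w_0|$. The right side of the equation is then bounded by $CK$. The Lipschitz bound follows from (B), used in unit balls at boundary points and then in the interior. Statement (1) is the comparison principle.

For (2), let $m$ be the maximum of $w^\ep-(w_0)_\ep$, attained at $x$. If $\bar B(x,2\ep)\not\subseteq U$, then $m\leq CK\ep$. Otherwise we apply (C) both to $w$ and to the supersolution near $x$, and obtain
\[
f(x)-2F\ep-4\sigma\ep^{-2}\leq-\IL^\ep(w_0)_\ep(x)\leq-\IL^\ep w^\ep(x)\leq f(x)-Km+CK^2\ep .
\]
In both cases $K(w-w_0)\leq Km\leq C(K^2\ep+\sigma\ep^{-2})$.
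\end{proof}

We can now shrink a wall and lay it along a curve.

\begin{lem}\label{lem:insert}
Let $(u,v)$ be a wall with profiles $(L_u,L_v)$, error $\ep<1$, and complexity $F$. Let $\Gamma$ be compact and $M\geq2$. Suppose that $\Phi=(g,y)$ is defined in the $1/M$-neighborhood of $\Gamma$, with $\|D\Phi\|_{C^\alpha}\leq M$, and that
\[
g=0,\qquad Dg\perp Dy,\qquad |Dg|=|Dy|\geq1/M\qquad\text{on }\Gamma.
\]
Let $0\leq\zeta\leq1$ be $M$-Lipschitz. If $\delta\leq(\ep/MF)^C$, then there is a $\delta^{-C}$-admissible pair $(u_1,v_1)$ in $\{|g|<\delta,\ \dist(\cdot,\Gamma)<2M\delta\}$ with
\begin{equation}\label{inserted}
|u_1-L_u(g)+\delta\zeta|\leq2\ep\delta,\qquad |v_1-L_v(g)|\leq2\ep\delta .
\end{equation}
Its right-hand side $f_1$ is smooth, and $|D^jf_1|\leq C(j)\,\delta^{-C(j+1)}$. The function $y$ may be multivalued, provided the wall is periodic in $x_2$ and the periods of $y/\delta$ are multiples of its period.
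\end{lem}

\begin{proof}
Rescale space and values by $1/\delta$, and put $\hat\Phi(x):=\Phi(\delta x)/\delta$. Let $U$ be the rescaled version of $\{|g|<3\delta/2,\ \dist(\cdot,\Gamma)<3M\delta\}$, and set
\[
u_0:=u\circ\hat\Phi-\zeta(\delta\,\cdot),\qquad v_0:=v\circ\hat\Phi .
\]
These functions extend from $\bar U$ to $(MF)^C$-Lipschitz functions on $\R^2$.

On any unit ball centered in $U$, the map $\hat\Phi$ is within $M^C\delta^\alpha$, in $C^1$, of a similarity $S$ with some ratio $a\geq1/M$. Put $\mu:=M^{-2}F^{-1}$. On the concentric ball of radius $c/M$, the function $u\circ S$ is a subsolution for $a^2f\circ S$, and $v\circ S$ is a supersolution for $a^2f\circ S+\mu$.

Let $\hat f\geq0$ be the mollification of $|D\hat\Phi_1|^2f\circ\hat\Phi$ at scale $(MF)^{-C}$. On each of the smaller balls, $|\hat f-a^2f\circ S|\leq\mu/5$. Hence $u_0$ is locally within $(MF)^C\delta^\alpha$ of subsolutions for $\hat f+\mu/5$. Likewise $v_0$ is that close to supersolutions for $\hat f+4\mu/5$.

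Apply Lemma \ref{lem:correct} to $u_0$ and to $v_0$. Choose $K$, then the step size in (2), and then $\delta$, each as a suitable power of $MF/\ep$. We obtain a subsolution for $\hat f+2\mu/5$ within $\ep$ of $u_0$, and a supersolution for $\hat f+3\mu/5$ within $\ep$ of $v_0$. Scaling back gives the lemma.
\end{proof}

\begin{lem}\label{lem:splice}
Let $g$ be smooth and infinity harmonic, with $|Dg|=1$. Let $(u_1,v_1)$ be admissible in $\{|g|<\delta\}$, with right-hand side $f_1$, and within $\sigma\delta$ of $(L_u(g),L_v(g))$. Set
\[
u:=\max\{L_u(g)+20\sigma|g|,\ u_1+2\sigma\delta\},\quad
v:=\min\{L_v(g)-20\sigma|g|,\ v_1-11\sigma\delta\}.
\]
These functions equal their first entries for $|g|\geq2\delta/3$, and so extend to all values of $g$. They are a subsolution and a supersolution for $\chi(g/\delta)f_1$. Here $\chi$ is any cutoff equal to $1$ on $[-\frac14,\frac14]$ and supported in $(-\frac12,\frac12)$.
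\end{lem}

\begin{proof}
The second entry of $u$ is strictly larger on $\{g=0\}$, and strictly smaller for $|g|>3\delta/20$. The second entry of $v$ is strictly smaller for $|g|<\delta/2$, and strictly larger for $|g|>3\delta/5$. The first entries are infinity harmonic away from $\{g=0\}$.
\end{proof}

\section{The first absorber}\label{sec:first}

The construction in this section uses a row of small rounded cone tips. A subsolution can use them to change its slope. A steeper supersolution passes through them at almost no cost.

\begin{prop}\label{prop:first}
Put $\beta:=4\eta$ and $\kappa:=(1-\eta)\beta$. There is $F_0=F_0(\eta)$ with the following property. For every $\Lambda\in[1,1+\eta]$ there are $F_0$-Lipschitz functions $u,v,f$ on $\R^2$, with $0\leq f\leq F_0$, such that:
\begin{enumerate}
\item $u$ is a subsolution and $v$ an $F_0$-nondegenerate supersolution for $f$;
\item $u=\Lambda x_1$, $v=x_1$, and $f=0$ for $x_1\leq0$;
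\item $|u+\kappa x_1|\leq F_0$ and $|v+\beta x_1|\leq F_0$ for $x_1\geq0$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose a smooth function $V$ with $V(s)=s$ for $s\leq0$, $V''<0$ on $(0,5)$, $V'(1)<-\kappa$, and $V'=-\beta$ on $[5,\infty)$. Let $0\leq\chi\leq1$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Define $W$ by
\[
W''=(1-\eta)\chi V'',\qquad W(s)=\Lambda s\ \text{ for }s\leq0.
\]
Then $W'<0$ on $[1,\infty)$. We regard $V$ and $W$ as functions of $x_1$.

Let $G$ be smooth, even, and concave, with $G''(0)<0$ and $G(s)=-\kappa|s|$ for $|s|\geq1$. For small $\rho>0$ put
\[
g_\rho(x):=\rho\,G(|x|/\rho),\qquad f_\rho:=-\IL g_\rho=-\rho^{-1}G''(|x|/\rho).
\]
With $z_j:=(4,j)$, $j\in\Z$, set $f:=-W''+\sum_jf_\rho(\cdot-z_j)$. Patch $W$, on $\{x_1<4\}$, with
\[
W(4)+\kappa+\max_j g_\rho(\cdot-z_j)\quad\text{on }\{x_1>2\}.
\]
The second function is the larger on $\{x_1=4\}$ and the smaller on $\{x_1=2\}$. This defines $u$.

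The function $V$ is a nondegenerate supersolution for $f$ except near the points $z_j$, where we must modify it. Let $z$ be one of these points and let $B:=B(z,1/4)$. For small $\gamma>0$, the function
\[
\tilde V:=V+\gamma\bigl(|x-z|^2-\tfrac1{32}\bigr)
\]
satisfies $-\IL\tilde V>0$ and $|D\tilde V|>\kappa$ in $\bar B$. Let $w_\rho$ solve
\[
-\IL w_\rho=f_\rho(\cdot-z)+\rho\ \text{ in }B,\qquad w_\rho=\tilde V\ \text{ on }\partial B.
\]
For each $k>1$, the function $\varphi_{\rho,k}:=kg_\rho(x-z)-\rho|x-z|^2$ is a smooth strict supersolution of this equation. So the $w_\rho$ are bounded, and by (B) they are equicontinuous. Along a sequence $\rho\to0$ they converge uniformly to a function $w$ which is infinity harmonic in $B\setminus\{z\}$.

We claim that $w\leq\tilde V$. Otherwise $w-\tilde V$ has an interior maximum. Since $-\IL\tilde V>0$, this maximum must be at $z$, and the singularity there is not removable. By (E),
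\[
w=w(z)+a|x-z|+o(|x-z|),\qquad a\leq-|D\tilde V(z)|<-\kappa .
\]
Choose $k>1$ with $k\kappa<|a|$. Then $w+k\kappa|x-z|$ has a strict local maximum at $z$. Hence $w_\rho-\varphi_{\rho,k}$ has a local maximum near $z$ for some small $\rho$, which is impossible. The claim follows.

We may therefore fix $\rho<1/8$ such that $w_\rho<V$ in $B(z,1/8)$. We also have $w_\rho>V$ near $\partial B$. Replace $V$ by $\min\{V,w_\rho\}$ in each of the disks $B(z_j,1/4)$. The result is the required $v$. Neither $v$ nor $f$ depends on $\Lambda$.
\end{proof}

\section{A periodic infinity harmonic function}\label{sec:h}

\begin{prop}\label{prop:h}
There are a $1$-Lipschitz function $h$ on $\R^2$, even and $1$-periodic in $x_2$, and a point $p$ on the negative $x_1$-axis, with the following properties.
\begin{enumerate}
\item The function $h$ is $C^1$ and infinity harmonic outside $p+\Z e_2$, and $h(x)-L(x_1)$ is bounded.
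\item For some $c_0>0$, as $\ell\to0$,
\[
\ell^{-4/3}h(\ell x)\to c_0\bigl(|x_1|^{4/3}-|x_2|^{4/3}\bigr)
\]
locally in $C^1$, and locally in $C^2$ off the axes. Also $|Dh|\geq c\min\{1,\dist(x,\Z e_2)^{1/3}\}$.
\item There is a continuous, even, $1$-periodic function $\omega$, with $\omega(s)=o(|s|)$ at $0$, such that $h<0$ on the curve $\{x_1=\omega(x_2)\}$ outside $\Z e_2$. Also $h<0$ on the half-lines $\{x_2=\pm\frac12,\ x_1\leq\omega(\frac12)\}$.
\item We have $h>0$ on the segment $[p,0)$, and $h(p)=1/(4\pi)$.
\end{enumerate}
\end{prop}

We call the curve in (3) the \emph{valley}.

\begin{proof}
Let $\Theta(\tau,\theta):=\frac1{2\pi}\sum_{k\in\Z}e^{-k^2\tau}\cos k\theta$ be the heat kernel of the circle, extended by zero to $\tau\leq0$. Put $T:=\log2$ and
\[
\phi(\tau,\theta):=\tfrac12\Theta(\tau-T,\theta)-\Theta(\tau,\theta)+\tfrac1{4\pi},
\qquad(\tau,\theta)\in R:=(0,\infty)\times(0,\pi).
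\]
Then $\phi_\tau=\phi_{\theta\theta}$, and $\phi$ is smooth on $\bar R$ except at the poles $(0,0)$ and $(T,0)$. The first two Fourier modes cancel for $\tau>T$, so that
\begin{equation}\label{modes}
\phi=\tfrac7\pi e^{-4\tau}\cos2\theta+O(e^{-9\tau})\quad\text{as }\tau\to\infty,
\end{equation}
together with all derivatives.

\emph{Step 1: The zeros of $\phi_\theta$.}
For $\tau>0$, the function $m(\tau,\theta):=-\Theta_\theta/\sin\theta$ is smooth, even in $\theta$, and positive on $[0,\pi]$. Hence $\phi_\theta>0$ in $R$ for $\tau\leq T$.

Now let $s=\tau-T>0$ be small. The Gaussian expansion of $\Theta$ shows that $m(s,\cdot)\to0$ uniformly away from $\theta=0$. Near $\theta=0$ it gives
\[
m(s,0)\to\infty,\qquad \partial_\theta\log m(s,\theta)=-\theta/(2s)+O(\theta).
\]
So $\phi_\theta=(m(\tau,\theta)-\frac12m(s,\theta))\sin\theta$ has exactly four zeros on the circle. By \eqref{modes}, the same holds for large $\tau$. By (F), there are four simple zeros for every $\tau>T$.

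These zeros are $0$, $\pi$, and $\pm\vartheta(\tau)$, where $\vartheta$ is smooth. We have $\phi_\theta<0$ on $(0,\vartheta)$ and $\phi_\theta>0$ on $(\vartheta,\pi)$. As $\tau\downarrow T$, both $\vartheta$ and $\Theta(\tau-T,\vartheta)$ tend to $0$. As $\tau\to\infty$, we have $\vartheta\to\pi/2$.

\emph{Step 2: The hodograph map.}
Identify $\R^2$ with $\mathbb C$. By the heat equation, the relations
\begin{equation}\label{hodo}
X_\theta=e^{\tau+i\theta}\phi_\theta,\qquad X_\tau=e^{\tau+i\theta}(\phi_\tau-i\phi_\theta)
\end{equation}
are compatible. They define a map $X:R\to\mathbb C$, which we normalize by $X\to0$ as $\tau\to\infty$. Its Jacobian is $e^{2\tau}\phi_\theta^2$, and
\begin{equation}\label{grad}
d\phi=\langle e^{-\tau+i\theta},dX\rangle .
\end{equation}
The values $X(\tau,\pi)$ are real, and
\[
X(\tau,\theta)=X(\tau,\pi)-e^\tau\int_\theta^\pi\phi_\theta(\tau,t)e^{it}\,dt .
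\]
In particular, $\operatorname{Im}X(\tau,0)=e^\tau\int_0^\pi\phi\cos t\,dt$. This equals $-\frac12$ for $\tau<T$ and $0$ for $\tau>T$.

Let $p:=X(0,\pi)$ and $p':=\lim_{\tau\uparrow T}X(\tau,0)$. Integrating by parts near the two poles gives
\begin{equation}\label{poles}
X=p-\Theta(\tau,\theta)+O(1),\qquad X=p'+\Theta(\tau-T,\theta)+O(1),
\end{equation}
respectively. The errors are $o(1)$ along sequences on which the displayed value of $\Theta$ stays bounded.

On the sides $\theta=0$ and $\theta=\pi$, the sign of $\phi_\tau=\phi_{\theta\theta}$ is given by Step 1. So \eqref{hodo} shows that $X$ is monotone along each of the three pieces into which $(T,0)$ divides these sides. The finite boundary values of $X$ are therefore as follows:
\[
\begin{array}{c|c}
\text{part of }\partial R&\text{limits of }X\\ \hline
(0,0)&p+(-\infty,0]\\
\tau=0,\ \theta>0&p\\
\theta=\pi,\ \tau>0&(p,0)\\
\tau=\infty&0\\
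\theta=0,\ \tau>T&(0,\infty)\\
(T,0)&p'+[0,\infty)\\
\theta=0,\ 0<\tau<T&p'+(-\infty,0)
\end{array}
\]
They cover the boundary of the strip $\Sigma:=\{-\frac12<x_2<0\}$.

\emph{Step 3: $X$ is a homeomorphism onto $\Sigma$.}
Along $\theta=\vartheta(\tau)$ we have $dX/d\tau=e^{\tau+i\vartheta}\phi_\tau$, with $\phi_\tau>0$. The image of this curve is thus a graph $x_1=\omega(x_2)$ running from $p'$ to $0$. Along it $\phi$ increases to $0$.

Fix $a\in(-\frac12,0)$, and let $\tau_a$ be the time at which this graph has height $a$. We have $\partial_\theta x_2=e^\tau\phi_\theta\sin\theta$. Hence the set $\{\operatorname{Im}X=a\}$ consists of two branches which meet at $(\tau_a,\vartheta(\tau_a))$. One lies in $\{\phi_\theta>0\}$ and is parametrized by $\tau\in(0,\tau_a)$. The other lies in $\{\phi_\theta<0\}$ and is parametrized by $\tau\in(T,\tau_a)$.

On both branches, $dx_1/d\tau=e^\tau\phi_\theta/\sin\theta$. By Step 2, their free ends go to $x_1=-\infty$ and $x_1=+\infty$, respectively. So $X$ maps $\{\operatorname{Im}X=a\}$ bijectively onto the line $\{x_2=a\}$. The same monotonicity in $\theta$ shows that $X(R)\subseteq\Sigma$. Thus $X$ is a continuous bijection onto $\Sigma$, and hence a homeomorphism.

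\emph{Step 4: The function $h$.}
Put $h:=\phi\circ X^{-1}$. By \eqref{grad}, $h\in C^1(\Sigma)$ and $Dh=e^{-\tau+i\theta}$. The table and \eqref{poles} show that $h$ extends continuously to $\bar\Sigma$. The gradient also extends continuously, except at $p$, and it is horizontal on $\partial\Sigma$. Extend $h$ and $\omega$ by even reflections.

Let $x\notin p+\Z e_2$ be a point with $Dh(x)\neq0$. We claim that $x$ is the starting point of both an ascending and a descending gradient curve along which $|Dh|\geq|Dh(x)|$.
\begin{itemize}
\item Where $\phi_\theta\neq0$, use the image of a line $\tau=\text{const}$.
\item At a simple zero of $\phi_\theta$, such a line provides one of the two curves. The curve of zeros, followed toward smaller $\tau$, provides the other, because $\phi_\tau=\phi_{\theta\theta}$.
\item On the two rays corresponding to the poles, $h$ is affine and we use the ray. At $p'$ we descend along $p'+(-\infty,0)$.
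\end{itemize}

Let $\gamma$ be the ascending curve, parametrized by arclength. Then $h(\gamma(s))\geq h(x)+s|Dh(x)|$, while $|\gamma(s)-x|\leq s$. Taylor expansion now gives $\IL\varphi(x)\geq0$ for every $\varphi$ touching $h$ from above at $x$. The descending curve gives the opposite inequality for test functions from below. Critical points impose no condition when $f\equiv0$ \cite[Remark 2.2]{AS}. So $h$ is infinity harmonic outside $p+\Z e_2$.

The boundedness of $h-L$ follows from \eqref{poles}. By \eqref{modes} and \eqref{hodo},
\[
X=\tfrac{28}{3\pi}e^{-3\tau}(\cos^3\theta-i\sin^3\theta)+O(e^{-8\tau}),
\]
together with all derivatives. The leading terms here and in \eqref{modes} parametrize a multiple of $|x_1|^{4/3}-|x_2|^{4/3}$, which gives (2). Statements (3) and (4) follow from the monotonicity of $\phi$ along the curves described above.
\end{proof}

\section{From absorbers to relays}\label{sec:cell}

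\begin{prop}\label{prop:cell}
There is an absolute constant $c_1\in(0,1)$ such that the following holds for small $\eta$. Let $1\leq\lambda\leq1+\eta$ and $0<\beta\leq4\eta$. If there is a $(\lambda,\beta)$-absorber of complexity $F\geq1/\beta$, then there is a relay with ratio $\lambda$, error $C\eta\beta^{c_1}$, and complexity $F^C$.
\end{prop}

\begin{proof}
Put
\[
\ell:=\beta^{c_1},\qquad\gamma:=\beta^3,\qquad\sigma:=\beta^4,\qquad\lambda':=\lambda-\gamma,\qquad g:=h-c_0\ell^{4/3}.
\]
The exponent $c_1$ is chosen in Step 2. Note that $\ell$ is small when $\eta$ is. Everything below is repeated periodically in $x_2$.

Consider the cell $\{|x_2|<\frac12,\ x_1<\omega(x_2)\}$, and let $I$ be the part of it where $g>0$. By the maximum principle, every component of $I$ contains $p$. By the minimum principle, $I$ has no holes. So $I$ is bounded by a $C^1$ Jordan curve $\Gamma$, on which $|Dg|\geq c\ell^{1/3}$. We will flatten $h$ in $I$.

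\emph{Step 1: Two subsolutions near the saddle.}
Fix a small absolute constant $\rho$. Let $D$ be the union of $\{x_1>\omega(x_2)\}$ and the periodic translates of
\[
\bigl\{x\in B(0,\rho):x_1>-\tfrac12\max\{\ell,|x_2|\}\bigr\}.
\]
By Proposition \ref{prop:h}, the sets $\bar D$ and $\bar I$ are disjoint. Each point of $\partial D$ either satisfies $h\leq-c$, or lies on a translate of the broken line $x_1=-\frac12\max\{\ell,|x_2|\}$. Within distance $c\ell$ of this line we have $g<0$ and $\partial_1h\leq-2c_2\ell^{1/3}$, for some $c_2>0$.

Introduce the coordinates
\[
d:=-g/(c_0\ell^{4/3}),\qquad q:=\ell^{-2/3}\bigl(|x_1|^{2/3}+|x_2|^{2/3}\bigr).
\]
For the limit function in Proposition \ref{prop:h}(2), $q$ is constant along gradient lines. Choose $c_3>0$ so small that $|\partial_1h|\leq\frac12c_2\ell^{1/3}$ wherever $|x_1|\leq2c_3\ell$ and $q\leq9$. Define
\begin{align*}
G&:=\{x_1<-c_3\ell,\ x_2>0,\ 2<q<8,\ d>0\},\\
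E&:=\{x_1<0<x_2,\ 3<q<7,\ |d|<\tfrac12\}.
\end{align*}
After rescaling by $\ell$, both sets stay in a fixed compact set away from the axes. We have $d\leq66$ in $G$.

Let $\chi\geq0$ be smooth, with $\chi(2)=\chi(8)=70$ and $\chi(3)=\chi(7)=0$. Require also that $\chi\leq\frac14$ on $[3,7]$ and $\chi=\frac14$ on $[4,6]$. Put
\[
\xi:=d-\chi(q),\qquad \psi:=30\,\eta\,c_0\ell^{4/3}\bigl(e^{C_1\xi}-1\bigr).
\]
In rescaled variables, the derivative of $\xi$ along $Dh$ is bounded away from zero in $G$, and $h$ is bounded in $C^2$ there. So the linearization of $\IL$ at $h$, applied to $e^{C_1\xi}$, is at least $(cC_1^2-CC_1)e^{C_1\xi}$. Fix $C_1\geq1$ so that this is positive. For small $\eta$ it follows that
\begin{equation}\label{barrier}
\lambda'g+\psi\ \text{ is infinity subharmonic in }G.
\end{equation}

Let $z$ be the point of $\Gamma\cap E$ with $q=5$. Take $r=c\ell$ so small that $\bar B(z,2r)$ lies in $E\cap\{4<q<6,\ |d|<\frac14\}$. From the choice of $\chi$,
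\begin{equation}\label{psi}
\begin{aligned}
&\psi\leq0&&\text{on }\bar G\cap\bigl(\Gamma\cup\bar B(z,r)\bigr),\\
&\psi<0&&\text{on }\bar G\cap\{q=2\text{ or }q=8\},\\
&\psi\geq15\eta|g|&&\text{on }\partial E\cap\{g\leq0\}.
\end{aligned}
\end{equation}

The second subsolution is a translate of $g$. With $t:=C_2\eta\ell$, set
\[
\hat g(x):=(1+C_3t)\,g(x+te_1)+c_2t\ell^{1/3}.
\]
This function is infinity harmonic in $D$. For $C_3$ large, $\hat g<g$ on the part of $\partial D$ where $h\leq-c$. By the mean value theorem, $\hat g<g$ on the broken line as well. The same theorem gives $\hat g\geq g+\frac14c_2t\ell^{1/3}$ on $\bar G\cap\{x_1=-c_3\ell\}$, a set contained in $D$. Here we take $\eta$ small after fixing $C_2$, so that $t/\ell$ is small. Since $\psi\leq C\eta\ell^{4/3}$, a large choice of $C_2$ yields
\begin{equation}\label{translate}
\hat g<g\ \text{ on }\partial D,\qquad
\lambda'\hat g>\lambda'g+\psi\ \text{ on }\bar G\cap\{x_1=-c_3\ell\}.
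\end{equation}

\emph{Step 2: The supersolution.}
On the arc $\Gamma':=\Gamma\setminus B(z,r/40)$, let $y$ be a primitive of $|Dg|$ with respect to arclength. By (D), $\Gamma$ is a $C^{1,\alpha}$ graph at scale $\ell^C$. Whitney's theorem \cite[Chapter VI]{St} therefore extends $y$ to a $C^{1,\alpha}$ function with $Dy=\pm(Dg)^\perp$ on $\Gamma'$, and with norm at most $\ell^{-C}$.

Let $\zeta$ be a cutoff equal to $1$ on $\bar B(z,r)$ and to $0$ outside $B(z,2r)$. Apply Lemma \ref{lem:insert} to the absorber, with $M=\ell^{-C}$ and $\delta=F^{-C}$. We obtain $u_1,v_1,f_1$ in the tube
\[
N:=\{x\text{ in the cell}:|g(x)|<\delta\}\setminus\bar B(z,r/20).
\]
They satisfy \eqref{inserted} with $\ep=\sigma$ and the profiles $L_u=L_{\lambda,-(1-\eta)\beta}$ and $L_v=L_{1,-\beta}$.

We patch $v_1$ with two outer pieces and a chain of cones. The outer pieces are
\begin{align*}
v_2&:=(1+2\gamma)\min_\pm g(\cdot\pm\sigma\delta e_2)+\gamma\delta
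&&\text{outside }\{x\in I:g\geq\delta\},\\
v_3&:=-(\beta+2\gamma)g+\gamma\delta
&&\text{in }\{x\text{ in the cell}:g>-\delta\}\setminus\{p\}.
\end{align*}
Both are $F^C$-nondegenerate supersolutions for $0$. For $v_2$ this holds because, near the saddle of either translate, the other translate is strictly smaller.

The cones remove the minimum of $v_3$ at $p$. Choose disks $B_j=B(y_j,r_j)$, $0\leq j\leq J$, as follows.
\begin{itemize}
\item The first has $r_0=r/4$, $|y_0-z|\leq r/10$, and $g(y_0)\leq-c\ell^{4/3}$.
\item The others lie in $I$, at distance at least $c\ell$ from $\Gamma$, and have $r_j\geq c\ell$.
\item We have $0<|y_{j+1}-y_j|<r_j/2$ and $0<|p-y_J|<r_J/2$.
\end{itemize}
By parts (2) and (4) of Proposition \ref{prop:h}, this is possible with $J\leq C|\log\ell|$. Indeed, we reach the negative $x_1$-axis in boundedly many steps. We then follow it with radii proportional to $|x_1|$.

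On $B_j\setminus\{y_j\}$ we use the cone
\[
\delta-A_j\bigl(1-|x-y_j|/r_j\bigr),\qquad A_j:=3^{J+1-j}\beta .
\]
We have $A_0\leq\beta\ell^{-C}$. Fix $c_1$ so small that $A_0\leq\ell^2$.

Now check the patching conditions.
\begin{itemize}
\item On $\partial B_j$ the cone exceeds $v_2$ or $v_3$.
\item At $y_0$ the first cone exceeds $v_2$. At $y_{j+1}$, cone $j+1$ exceeds cone $j$.
\item At $p$ the piece $v_3$ exceeds the last cone.
\item Where $g=-\delta$ in the cell, $v_1$ and $v_3$ exceed $v_2$. Where $g=\delta$, $v_1$ and $v_2$ exceed $v_3$.
\item On $\bar N\cap\partial B(z,r/20)$, the piece $v_1$ exceeds the first cone.
\end{itemize}

Call the patched function $v$. It equals $v_1$ on $N\cap\{|g|\leq\delta/4\}$ outside $B(z,r/2)$. Let $f_2$ be $f_1$ times a cutoff which is supported in this set and equals $1$ on
\[
N':=\bigl(N\cap\{|g|<\delta/8\}\bigr)\setminus\bar B(z,r).
\]
Then $v$ is an $F^C$-nondegenerate supersolution for $f_2$.

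From now on we work in the strip $\{|x_1|<2R\}$, where $R:=1/(\eta\ell)$. By Lemma \ref{lem:strict}, we may change $v$ by at most $\sigma\delta$ so that $-\IL v\geq f_2+\mu$, with $\mu=F^{-C}$.

Next apply Lemma \ref{lem:correct}(1), with right-hand side $f_2+\mu$ and $K=F^C$. As the domain, take a neighborhood of $\bar I\cup\bar E$ compactly contained in $\{|x_2|<\frac12\}$. We obtain $\tilde v$ with $v-\sigma\delta\leq\tilde v\leq v$ and
\[
-\IL\tilde v\geq f_2+\mu+K(v-\tilde v)
\]
in the whole strip, with equality near $\bar I\cup\bar E$. The inequality holds on the boundary of the neighborhood because $v$ touches $\tilde v$ from above there. Set
\[
f:=f_2+(1-2\eta)\mu+K(v-\tilde v).
\]
Then $-\IL\tilde v\geq f+2\eta\mu$, and $(1-2\eta)\tilde v$ is a subsolution for $f$ near $\bar I\cup\bar E$. Outside $B(z,r/2)$ we have
\begin{equation}\label{vbounds}
\begin{aligned}
&|\tilde v-L_v(g)|\leq4\sigma\delta&&\text{in }N\cap\{|g|\leq\delta/4\},\\
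&(1+2\gamma)g-4\sigma\delta\leq\tilde v\leq g+4\sigma\delta&&\text{in }\bar E\cap\{g\leq0\}.
\end{aligned}
\end{equation}

\emph{Step 3: The subsolution.}
Put $b:=100\sigma\delta$. We patch the following five subsolutions for $f$:
\begin{align*}
&u_1&&\text{in }N',\\
&u_2:=\lambda'g-2b&&\text{outside }\bar I\cup\bar B(z,r),\\
&u_3:=u_2+\psi&&\text{in }G\setminus\bar B(z,r),\\
&u_4:=\lambda'\hat g-2b&&\text{in }D,\\
&u_5:=(1-2\eta)\tilde v-b&&\text{in }I\cup E.
\end{align*}
These domains and their periodic translates cover the strip. We check the boundary of each, using \eqref{inserted}, \eqref{vbounds}, and the fact that $\sigma$ is much smaller than both $\gamma$ and $\eta\beta$.

\emph{The piece $u_1$.} Where $g=-\delta/8$, we have $u_2-u_1\geq\gamma\delta/8-3b>0$. Where $g=\delta/8$, we have $u_5-u_1\geq\eta\beta\delta/8-2b>0$. On $\partial B(z,r)$ we have $\zeta=1$. Since $L_u\leq(1-2\eta)L_v$, it follows that $u_5-u_1\geq\delta-2b>0$ there.

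\emph{The piece $u_2$.} On $\Gamma$ it equals $-2b$. This is less than $u_1$ outside $E$, where $\zeta=0$. It is less than $u_5$ on $\Gamma\cap E$ outside $B(z,r)$. On $\partial B(z,r)\cap\{g\leq0\}$ we have $u_2<u_5$, because $(1-2\eta)(1+2\gamma)\leq\lambda'$.

\emph{The piece $u_3$.} On $\Gamma$ and on $\partial B(z,r)$, \eqref{psi} gives $u_3\leq u_2$, so the previous paragraph applies. On the rest of the sides $q=2$ and $q=8$ we have $u_3<u_2$. On the end $x_1=-c_3\ell$ we have $u_3<u_4$, by \eqref{translate}.

\emph{The piece $u_4$.} By \eqref{translate}, $u_4<u_2$ on $\partial D$.

\emph{The piece $u_5$.} On $\Gamma\setminus E$ we have $u_5\leq-b+4\sigma\delta<u_1$. It remains to consider a point of $\partial E$ with $g<0$. Recall that $\lambda-(1-2\eta)\leq3\eta$. If $|g|\leq b/(6\eta)$, the point lies in $N'$, and
\[
u_1-u_5\geq b-3\eta|g|-6\sigma\delta>0 .
\]
If $|g|\geq b/(6\eta)$, then \eqref{psi} gives
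\[
u_3-u_5\geq12\eta|g|-b-4\sigma\delta>0 .
\]

The patched function $u$ is thus a subsolution for $f$, and $(u,\tilde v)$ is $F^C$-admissible.

\emph{Step 4: Conclusion.}
We have $\gamma+t\leq C\eta\ell$, and $h-L$ is bounded. Hence
\[
|u-\lambda L(x_1)|+|\tilde v-L(x_1)|\leq C\quad\text{for }|x_1|<2R.
\]
Zooming out by $R$ gives a relay with error $C/R=C\eta\beta^{c_1}$.
\end{proof}

\section{Iteration and nonuniqueness}\label{sec:iteration}

We first record the effect of a single relay. Suppose $(u,v)$ is a relay with ratio $\lambda\leq1+\eta$ and small error $\ep$. Since $f\geq0$, multiplying $u$ by a constant less than $1$ gives a relay with any smaller ratio $\lambda'$.

Use this relay either on a line, or on a circle by means of Lemma \ref{lem:insert}. Then apply Lemma \ref{lem:splice} with $\sigma=2\ep$. Across the layer, the slopes of $(u,v)$ change from
\[
(\lambda'-40\ep,\ 1+40\ep)\qquad\text{to}\qquad(\lambda'/2+40\ep,\ 1/2-40\ep).
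\]
We may also multiply $u,v,f$ by a common positive constant. So, for any $a>0$ and $1\leq\Lambda\leq\lambda-C\ep$, we obtain a layer which changes the slopes
\begin{equation}\label{cross}
(\Lambda a,a)\ \text{ to }\ (\Lambda'a',a'),\qquad\text{where }\ \frac a3\leq a'\leq\frac a2,\quad\Lambda\leq\Lambda'\leq\Lambda+C\ep .
\end{equation}
The supersolution remains nondegenerate.

\begin{lem}\label{lem:stack}
Suppose there is a relay with ratio $\lambda\leq1+\eta$, error $\ep\leq\eta$, and complexity $F$. Let $m\geq1$ be an integer with $\lambda-Cm\ep\geq1$. Then there is a $(\lambda-Cm\ep,\beta)$-absorber, where
\[
4\eta\,3^{-m}\leq\beta\leq4\eta\,2^{-m},
\]
whose complexity is at most $(FF_0/\beta)^C$.
\end{lem}

\begin{proof}
Start with the slopes $(\lambda-Cm\ep,1)$ on the left. Place $m$ layers of the form \eqref{cross} on parallel lines, spaced $4$ apart. Behind them the slopes are $(\Lambda a,a)$, with $1\leq\Lambda\leq\lambda$ and $3^{-m}\leq a\leq2^{-m}$.

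Continue with $a$ times a translate of the triple from Proposition \ref{prop:first}, and put $\beta:=4\eta a$. The resulting pair is within $C(m+F_0)$ of the profiles of an absorber. Zoom out by $R=C(m+F_0)\beta^{-4}$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm:relay}]
Zooming out in Proposition \ref{prop:first} gives a $(1+\eta,4\eta)$-absorber. Proposition \ref{prop:cell} turns it into a relay with ratio $\lambda_0:=1+\eta$ and error $\ep_0:=C\eta^{1+c_1}$.

Suppose we have a relay with ratio $\lambda_n$, error $\ep_n$, and complexity $F_n'$. Apply Lemma \ref{lem:stack} with $m=\lceil(2/c_1)\log_2(1/\ep_n)\rceil$, and then apply Proposition \ref{prop:cell}. For small $\eta$ we obtain a relay with
\[
\ep_{n+1}=\ep_n^2,\qquad
\lambda_{n+1}\geq\lambda_n-C\ep_n|\log\ep_n|,\qquad
F'_{n+1}\leq(F'_nF_0/\ep_n)^C .
\]
The total loss in the ratio is at most
\[
C\sum_n\ep_n|\log\ep_n|\leq C\eta^{1+c_1}|\log\eta| .
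\]
We now fix $\eta$ so small that this is less than $\eta/2$. The induction then continues indefinitely, with $\lambda_n\geq1+\eta/2$.

Finally, $|\log\ep_n|=2^n|\log\ep_0|$ and $\log F'_n\leq C^{n+1}$. Given $\ep$, take the first $n$ with $\ep_n\leq\ep$, and lower the ratio to $1+\eta/2$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thm:main}]
Let $k_0$ be large. For each $k\geq k_0$, take a relay with ratio $1+\eta/2$ and error $k^{-2}$. We lay it along the circle $|x|=1/k$, using Lemma \ref{lem:insert} with
\[
g=1/k-|x|,\qquad y=k^{-1}\arg x,\qquad\zeta=0 .
\]
The thickness $\delta_k$ may be chosen so that
\begin{equation}\label{thick}
\exp\bigl(-C(\log k)^C\bigr)\leq\delta_k\leq k^{-3},
\end{equation}
and so that $2\pi/(k\delta_k)$ is a multiple of the period of the relay. The layers are then disjoint.

Start with the inward slopes $(1+\eta/4,1)$ in the annulus $1/k_0<|x|<1$, and apply \eqref{cross} at each circle in turn. The ratio never falls below $1+\eta/4$. It increases in total by at most $C/k_0$, so for large $k_0$ it stays in the range where \eqref{cross} applies. The slope of $v$ at the $k$th circle is at most $2^{k_0-k}$.

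Normalize so that $u(0)=v(0)=0$. We obtain $u,v\in C(\bar\Omega)$ and a function $f_0\geq0$ supported in the layers. In $\Omega\setminus\{0\}$, the function $u$ is a subsolution for $f_0$, and $v$ is a locally nondegenerate supersolution. Both are constant on $\partial\Omega$, and
\begin{equation}\label{gap}
u\leq(1+\eta/4)\,v<0\quad\text{on }\partial\Omega .
\end{equation}
In the $k$th layer,
\[
|D^jf_0|\leq C(j)\,2^{k_0-k}\,\delta_k^{-C(j+1)} .
\]
By \eqref{thick}, this tends to zero faster than every power of $1/k$. So $f_0$ is smooth in $\bar\Omega$ and vanishes to infinite order at the origin. Likewise, $|u|+|v|=o(|x|^2)$.

Choose a smooth function $\Psi$ with $\Psi(0)=0$, and with $1\leq\Psi'\leq1+\eta/8$ and $\Psi''<0$ on the range of $v$. By Lemma \ref{lem:strict},
\[
-\IL\Psi(v)\geq f_0+\mu\quad\text{in }\Omega\setminus\{0\},
\]
where $\mu$ has a positive lower bound outside each neighborhood of the origin. We may decrease $\mu$ so that it is smooth on $\bar\Omega$, positive off the origin, and zero at the origin. Put $f:=f_0+\mu$.

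Both $u$ and $\Psi(v)$ are $o(|x|^2)$, and $f(0)=0$. So the viscosity inequalities also hold at the origin. Thus $u-u|_{\partial\Omega}$ is a subsolution of \eqref{disk}, and $\Psi(v)-\Psi(v)|_{\partial\Omega}$ is a supersolution. By (A) and \eqref{gap},
\[
\bar u(0)\geq-u|_{\partial\Omega}\geq(1+\eta/4)\bigl|v|_{\partial\Omega}\bigr|>-\Psi(v)|_{\partial\Omega}\geq\underline u(0).
\]

Finally, let $s\in[\underline u(0),\bar u(0)]$. Solve $-\IL w=f$ in the punctured disk, with $w=0$ on $\partial\Omega$ and $w(0)=s$. Since $f>0$ there, (A) gives
\[
\bar u-\bar u(0)+s\ \leq\ w\ \leq\ \underline u-\underline u(0)+s .
\]
Equality holds in both inequalities at the origin. So a test function touching $w$ there also touches a vertical translate of $\bar u$ or of $\underline u$. Hence $w$ solves \eqref{disk}.
\end{proof}

\section{Open problems}\label{sec:open}

The construction needs slopes which decay faster than the complexity of the relays grows. This is why $f$ vanishes to infinite order at the origin.

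\begin{openproblem}
In the plane, can uniqueness fail for a continuous $f\geq0$ which satisfies $f(x)\geq c|x|^N$ for some finite $N$?
\end{openproblem}

Lemma \ref{lem:correct} uses the finite difference scheme for the normalized operator, and we have not treated other normalizations.

\begin{openproblem}
Does Theorem \ref{thm:main} hold for the equation $-\langle D^2u\,Du,Du\rangle=f$ in the plane?
\end{openproblem}

\end{document}
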